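\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{corol}[thm]{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\T{\mathbb{T}}
\def\SL{\mathrm{SL}}\def\SO{\mathrm{SO}}\def\Id{\mathrm{Id}}
\def\cD{\mathcal{D}}\def\cL{\mathcal{L}}\def\cJ{\mathcal{J}}\def\fm{\mathfrak{m}}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\begin{document}

\title[Smooth Approximation by Rotations]
{The Obstruction to Smooth Approximation by Rotations for Cocycles over Skew-shifts and Other Unipotent Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study smooth $\SL(2,\R)$-cocycles, in an arbitrary homotopy class, over Diophantine skew-shifts and nilsystems and over horocycle maps. We prove that a cocycle with positive Lyapunov exponent is a $C^\infty$-limit of cocycles smoothly conjugate to rotations if and only if it is not weakly monotonic. Weak monotonicity is an explicit $C^1$-open condition, which reduces to uniform hyperbolicity in degree zero. For positive exponents, this is the exact smooth form of a $C^0$ theorem of Avila, Bochi and Damanik. It determines all continuity points of the Lyapunov exponent in the smooth topology.
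\end{abstract}

\maketitle

\section{Statement of the Results}

In what follows, $X$ is a closed connected manifold of dimension $d\ge2$ and $f:X\to X$ is a \emph{Diophantine unipotent map}. By this we mean a $C^\infty$ diffeomorphism with two properties.

\begin{itemize}
\item[(U1)] There are a smooth frame $Y_1,\dots,Y_d$ and a unipotent matrix $U$ such that $Df\cdot Y_v=Y_{Uv}\circ f$, where $Y_v=\sum v_iY_i$. We declare the frame orthonormal. The normalized volume $\mu$ is then invariant.
\item[(U2)] There are $C,c>0$ such that for all $x$, all $n\ge1$ and all Lipschitz $\phi$,
$$
\Big|\frac1n\sum_{j=0}^{n-1}\phi(f^jx)-\int\phi\,d\mu\Big|\le Cn^{-c}\|\phi\|_{\rm Lip},
\qquad \dist(f^nx,x)\ge cn^{-C}.
$$
\end{itemize}

This class contains (see Appendix~\ref{a.ex}):
\begin{itemize}
\item the skew-shift $(x,y)\mapsto(x+\alpha,y+x)$ with $\alpha$ Diophantine, and its higher-dimensional versions;
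\item translations of nilmanifolds, including tori, that project to a Diophantine translation of the horizontal torus;
\item time-one maps of horocycle flows of compact hyperbolic surfaces.
\end{itemize}
Let $Z=\ker(U-\Id)$. For $v\in Z$, the flow of $Y_v$ commutes with $f$, and so preserves $\mu$. For the skew-shift, $Z$ is the $y$-direction.

\subsection{Results for General Cocycles}

A \emph{cocycle} is a map $A:X\to\SL(2,\R)$. Its iterates are $A^n(x)=A(f^{n-1}x)\cdots A(x)$, and its Lyapunov exponent is $L(A)=\lim\frac1n\int\log\|A^n\|\,d\mu$. It is \emph{uniformly hyperbolic} if $\inf_x\|A^n(x)\|$ grows exponentially. It is \emph{smoothly conjugate to rotations} if $B(fx)A(x)B(x)^{-1}\in\SO(2,\R)$ for some $B\in C^\infty(X,\SL(2,\R))$. We write $R_\theta$ for the rotation of angle $\theta$.

By Avila, Bochi and Damanik \cite[Theorem~1]{ABD}, uniform hyperbolicity is the only obstruction to $C^0$-approximation by cocycles conjugate to rotations, whatever the homotopy class. With derivatives, a larger obstruction appears. Consider the quadratic forms
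$$
F_v(x,u)=\det\big(A(x)u,\ (Y_vA)(x)u\big),\qquad u\in\R^2.
$$
We call a $C^1$ cocycle \emph{weakly monotonic} if there are $v\in Z$ and a continuous family $Q_x$ of quadratic forms on $\R^2$ such that
\begin{equation}\label{e.mono}
F_v(x,u)+Q_{fx}(A(x)u)-Q_x(u)>0\qquad\text{for all $x$ and all $u\ne0$.}
\end{equation}
This condition is $C^1$-open. It is invariant under smooth conjugacy, since a conjugacy $B$ only changes $Q$ by $\det(Bu,(Y_vB)u)$. A uniformly hyperbolic cocycle satisfies it with $v=0$: take for $Q$ the difference of the squared adapted norms of the unstable and stable components.

Our main result is:

\begin{thm}\label{t.main}
Let $A\in C^\infty(X,\SL(2,\R))$ have $L(A)>0$. The following are equivalent:
\begin{enumerate}
\item[(a)] $A$ is not weakly monotonic;
\item[(b)] $A$ is a $C^\infty$-limit of cocycles that are smoothly conjugate to rotations;
\item[(c)] $L$ is discontinuous at $A$ in the $C^\infty$ topology;
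\item[(d)] $L$ is discontinuous at $A$ in the $C^1$ topology.
\end{enumerate}
If $A$ is homotopic to a constant, the rotations in {\rm(b)} can be taken constant.
\end{thm}

Since $L$ is upper semicontinuous and nonnegative, \emph{its continuity points in $C^\infty(X,\SL(2,\R))$ are exactly the cocycles that are weakly monotonic or have zero exponent}.

Let $\phi:X\to\R/2\pi\Z$ be the angle in the polar decomposition of $A$. The \emph{degree} of $A$ is the linear form $\deg_vA=\int Y_v\phi\,d\mu$ on $Z$. It is invariant under homotopy and conjugacy. The implication (d)$\Rightarrow$(a) is part of the next statement.

\begin{thm}\label{t.obs}
If a $C^1$ cocycle $A$ satisfies \eqref{e.mono}, then $L$ is $C^1$-continuous at $A$. If moreover $\deg_vA=0$, then $A$ is uniformly hyperbolic.
\end{thm}

\begin{rem}
Over the skew-shift, $A(x,y)=\mathrm{diag}(2,1/2)R_{2\pi y}$ satisfies \eqref{e.mono} with $Q=0$. It has $L(A)=\log(5/4)$ by \cite{AB}, and its homotopy class contains no uniformly hyperbolic cocycle. So \cite[Theorem~1]{ABD} already fails in the $C^1$ topology.
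\end{rem}

\begin{corol}\label{c.classes}
Let $r\in\{1,2,\dots,\infty\}$.
\begin{enumerate}
\item[(a)] A generic $C^r$ cocycle is weakly monotonic or has zero exponent.
\item[(b)] In a homotopy class of nonzero degree, weak monotonicity is $C^r$-open and dense.
\item[(c)] In a homotopy class of degree zero that contains no uniformly hyperbolic cocycle, smooth conjugacy to rotations is $C^r$-dense.
\end{enumerate}
\end{corol}

\begin{proof}
It is enough to approximate smooth cocycles. Those that are weakly monotonic or have $L<\varepsilon$ form an open set, which is dense by Theorem~\ref{t.main}. This gives (a).

Avila \cite[Theorem~1]{A} proved that $L>0$ on a $C^\infty$-dense set whenever the base is not periodic on the support of the measure. With Theorems~\ref{t.main} and~\ref{t.obs}, this gives (c). It also reduces (b) to showing that a cocycle $R_\phi$ with $\deg_v>0$ is weakly monotonic. In that case $F_v=(Y_v\phi)\|u\|^2$, and $Y_v\phi$ is cohomologous to its Birkhoff averages, which are eventually positive.
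\end{proof}

An example for (c) is the class of $R_{2\pi x}$ over $(x,y)\mapsto(x+\alpha,y+3x)$. Homology excludes a continuous invariant line field there.

\begin{rem}
We do not decide whether every smooth cocycle with $L=0$ is a smooth limit of cocycles conjugate to rotations. Nor do we treat Liouville frequencies.
\end{rem}

We now compare with earlier work. The $C^0$ theorem was extended to minimal finite-dimensional bases in \cite{ABD2}. Both papers rest on Bochi's theorem \cite{B} that $L$ is $C^0$-discontinuous at every cocycle with $L>0$ that is not uniformly hyperbolic. Theorem~\ref{t.main} is also the smooth counterpart of that result. Over circle rotations, Wang and You \cite{WY} built particular smooth points of discontinuity, using very flat tangencies between stable and unstable directions. Our proof creates such a tangency near an arbitrary cocycle satisfying (a). It then uses the tangency to cancel all growth.

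Avila and Krikorian \cite{AK} introduced monotonic cocycles over translations, which is the case $Q=0$ of \eqref{e.mono}, and proved that $L$ is regular at them. The proof of Theorem~\ref{t.obs} adapts their variation of the rotation number. A one-frequency condition of the same kind as \eqref{e.mono}, a positive connection, is used by Xia and Xu \cite{XX}.

\subsection{Results for Schr\"odinger Cocycles}

For $V:X\to\R$, let $(H_x\psi)_n=\psi_{n+1}+\psi_{n-1}+V(f^nx)\psi_n$. The trivial homotopy class in Theorem~\ref{t.main} has the following consequence.

\begin{corol}\label{c.cantor}
Suppose that $f$ fibers smoothly over an irrational circle rotation, as in the first two families of examples. Let $r\in\{1,2,\dots,\infty\}$. Then uniform hyperbolicity is $C^r$-dense among cocycles homotopic to a constant, and $H_x$ has Cantor spectrum for generic $V\in C^r(X,\R)$.
\end{corol}

\begin{proof}
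By \cite{A} and Theorems~\ref{t.main} and~\ref{t.obs}, it suffices to approximate a constant rotation $R_\theta$. We finish as in \cite{ABD}. If $h\circ f=h+\alpha$, conjugation by $R_{2\pi jh}$ adds $2\pi j\alpha$ to $\theta$. So after a small change of $\theta$ the cocycle is conjugate to $\Id$, which is a limit of hyperbolic constants.

By \cite[Theorem~5]{ABD}, a Schr\"odinger cocycle that is a $C^r$-limit of uniformly hyperbolic cocycles is a $C^r$-limit of uniformly hyperbolic Schr\"odinger cocycles. By Johnson's theorem \cite{J}, each rational energy is therefore outside the spectrum for an open and dense set of $V$. The spectrum never has isolated points.
\end{proof}

For circle rotations, this corollary is due to Wang and Xu \cite{WX}. For large analytic potentials over skew-shifts and multi-frequency translations, the spectrum can contain intervals \cite{K,GSV}.

\section{Finite Segments and the Proof of Theorem~\ref{t.obs}}

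In \S\ref{ss.dir} we collect the algebra of boundary value problems along an orbit. In \S\ref{ss.rot} we relate them to the Lyapunov exponent, and in \S\ref{ss.obs} we prove Theorem~\ref{t.obs}.

We write $\|\cdot\|_k$ for the $C^k$ norm, and $C,c$ for positive constants that may change from line to line. By (U1), composition with $f^n$ increases $C^k$ norms by at most a polynomial factor in $n$. By (U2), every ball of radius $s\le1/2$ meets every orbit segment of length $s^{-C}$.

\subsection{Dirichlet Problems}\label{ss.dir}

A \emph{segment} is a sequence $A_0,\dots,A_{n-1}$ in a fixed bounded subset of $\SL(2,\R)$, usually $A_j=A(f^jx)$. For a sequence of vectors $u(j)\in\R^2$, let $q(j)$ be the first coordinate of $u(j)$, and put
$$
(\cD u)(j)=u(j+1)-A_ju(j).
$$
We call $u$ a \emph{solution} if $\cD u=0$. With $T=A_{n-1}\cdots A_0$, set
$$
b=T_{12},\qquad t=1/b,\qquad a^+=T_{11}/b,\qquad a^-=T_{22}/b.
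$$
The map $\cL u=(q(0),q(n),\cD u)$ has determinant $\pm b$. Let $\Gamma=\|\cL^{-1}\|\in(0,\infty]$. Let $u^\pm$ be the solutions with $u^-(0)=u^+(n)=e_2$, and put
$$
\Gamma'=\max_{i\le j}\|u^-(i)\|\,\|u^+(j)\|/|b|.
$$
We allow the coordinates at any chosen times to be rotated. Nothing below is affected by this.

\begin{lemma}\label{l.zeros}
Let $b(\theta)$ be the entry $b$ for the segment $(A_jR_\theta)$.
\begin{enumerate}
\item[(a)] Modulo $\pi$, it has $n$ real zeros $\theta_i$. With $\Phi(A)=\log\frac12(\|A\|+\|A\|^{-1})$, we have for all complex $\theta$
$$
\log|b(\theta)|=\sum_j\Phi(A_j)+\sum_i\log|2\sin(\theta-\theta_i)|+O(1).
$$
\item[(b)] Changing each matrix by at most $\varepsilon$ moves the zeros by at most $C\varepsilon$. Cutting the segment in two, replacing one matrix, or rotating the coordinates at an end changes the number of zeros in any arc of $\R/\pi\Z$ by $O(1)$.
\item[(c)] $c\Gamma'\le\Gamma\le Cn\Gamma'$ and $c\Gamma'\le1/\min|\theta_i|\le n\Gamma'$.
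\end{enumerate}
\end{lemma}

\begin{proof}
The angle of the image of $e_2$ increases strictly with $\theta$, by $n\pi$ over an interval of length $\pi$. This gives all the zeros of the trigonometric polynomial $b(\theta)$. Its leading coefficient has modulus $\exp(\sum\Phi(A_j)+O(1))$, because $|z^*Az|=e^{\Phi(A)}$ for $z=(1,i)/\sqrt2$. This proves (a).

As a circle map, an $\varepsilon$-perturbation of $A_j$ lies between $A_jR_{-C\varepsilon}$ and $A_jR_{C\varepsilon}$. This gives the first claim of (b). Define the \emph{winding} of a path of matrices as the increase of the angle of the image of a fixed vector. It changes by less than $\pi$ when the vector changes. Hence it is additive under pointwise products, up to $\pi$. The number of zeros in an arc is the corresponding winding divided by $\pi$, up to $1$. The rest of (b) follows.

The first comparison in (c) is variation of constants. For the second, consider $D=-R_{\pi/2}\frac{d}{ds}$ on $L^2([0,n],\R^2)$. Impose the interface conditions $u(j+1^+)=A_ju(j+1^-)$ and the boundary conditions $q(0^+)=q(n^+)=0$. This operator is self-adjoint, with eigenvalues $\theta_i+\pi\Z$. The kernel of $D^{-1}$ is symmetric. At points $s<s'$ in the unit cells $i\le j$, it equals $\pm u^-(i)u^+(j)^T/b$. So $c\Gamma'\le\|D^{-1}\|\le n\Gamma'$.
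\end{proof}

We will use the following facts repeatedly.

\emph{Derivatives.} Suppose that $\|A\|_l\le M$ and $\Gamma(x)\le\Gamma_0$. On the ball of radius $(CnM\Gamma_0)^{-C}$ about $x$, we have $\Gamma\le2\Gamma_0$ and
\begin{equation}\label{e.der}
\text{the derivatives of orders $1,\dots,l$ of $\cL^{-1}$ and $\log|b|$ are at most $(CnM\Gamma_0)^C$.}
\end{equation}
This follows from $d\cL^{-1}=-\cL^{-1}(d\cL)\cL^{-1}$ and $d\log|b|=\operatorname{tr}(\cL^{-1}d\cL)$. The same formulas bound the effect of a $C^l$-small change of $A$. Up to sign, $a^\pm$ are entries of $\cL^{-1}$.

\emph{Truncation.} If $T=T''T'$, then
\begin{equation}\label{e.trunc}
a^+-(a^+)'=-\frac1{(b')^2}\cdot\frac{b'b''}{b},\qquad t=\frac1{b'}\cdot\frac{b'}{b}.
\end{equation}
The second factors are entries of $\cL^{-1}$, up to sign. There is a symmetric formula for $a^-$.

\emph{Marked times.} Mark some times of a segment, including its ends. Call the pieces between consecutive marked times \emph{links}, and assume that they have $b\ne0$. Solutions correspond to values $q_j$ at the marked times that satisfy, at each interior marked time,
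\begin{equation}\label{e.jac}
\Lambda_jq_j=t_{j-1}q_{j-1}+t_jq_{j+1}.
\end{equation}
Here $t_j$ belongs to the link following the $j$th marked time, and $\Lambda_j$ is the sum of $a^+$ for that link and $a^-$ for the preceding one. Let $\cJ$ be the tridiagonal matrix of \eqref{e.jac} with zero boundary values. Solving first on each link gives
\begin{equation}\label{e.schur}
b=\pm\det\cJ\prod b_{\rm link},\qquad \Gamma\le(Cn\max\Gamma_{\rm link})^C(1+\|\cJ^{-1}\|).
\end{equation}

Let $E^-(g)=\left(\begin{smallmatrix}1&0\\g&1\end{smallmatrix}\right)$ and $E^+(s)=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$. A \emph{kick} of size $g$ at a marked time multiplies the matrix at that time on the right by $E^-(g)$. It adds $g$ to $\Lambda_j$ and changes nothing else in \eqref{e.jac}.

When the marked times along the orbit of $x$ are $n_-<0<n_+$, we write $\lambda(x)$ for the only $\Lambda_j$ and call it the \emph{matching function}. It vanishes exactly when there is a solution $\psi$ with $q(n_\pm)=0$ and $q(0)=1$. At such a point, differentiating $b=\lambda b_+b_-$ gives
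\begin{equation}\label{e.vel}
Y_v\lambda(x)=\sum_{n_-\le j<n_+}F_v(f^jx,\psi(j))\qquad(v\in Z).
\end{equation}

\subsection{The Distribution of Zeros}\label{ss.rot}

\begin{lemma}\label{l.thouless}
For each $C^1$ cocycle $A$ there is a probability measure $\nu_A$ on $\R/\pi\Z$ such that, for all orbit segments of length $n$ and all Lipschitz $g$,
$$
\Big|\frac1n\sum g(\theta_i)-\int g\,d\nu_A\Big|\le Cn^{-c}\|g\|_{\rm Lip}.
$$
It has no atoms, depends weakly continuously on $A$, and satisfies
\begin{equation}\label{e.thou}
L(A)=\int\Phi(A)\,d\mu+\int\log|2\sin\theta|\,d\nu_A(\theta).
\end{equation}
\end{lemma}

\begin{proof}
Let $\|g\|_{\rm Lip}=1$, and let $g_m(x)$ be the average of $g$ over the zeros for the segment of length $m$ at $x$. By Lemma~\ref{l.zeros}(b), $\|g_m\|_{\rm Lip}\le Cm^d$. Cut a segment of length $n$ into blocks of length $m$, and average over the $m$ ways of doing so. This shows that $g_n$ is the $n$th Birkhoff average of $g_m$, up to $O(1/m+m/n)$. By (U2),
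$$
g_n=\int g_m\,d\mu+O(1/m+m/n+m^dn^{-c}).
$$
So $g_n$ converges to a constant within $O(1/m)$ of $\int g_m\,d\mu$. Taking for $m$ a small power of $n$ gives the rate. Continuity in $A$ follows from Lemma~\ref{l.zeros}(b).

The Thouless formula \eqref{e.thou} is proved as in \cite{CS}. For non-real $z$, apply Lemma~\ref{l.zeros}(a) to all four matrix entries. This gives $L(AR_z)=\int\Phi(A)\,d\mu+\int\log|2\sin(z-\theta)|\,d\nu_A$. Both sides are subharmonic, so they agree for all $z$. Since $L\ge0$, there are no atoms.
\end{proof}

\begin{lemma}\label{l.growth}
Let $L(A)>0$ and $M\ge1$, and let $n$ be large. Suppose that a segment of length $n$ has $\Gamma\le n^M$, and that $\|A_j-A(f^jx)\|\le n^{-1/M}$ for all but $n/\log^2n$ indices. Then $|b|\ge e^{nL(A)/2}$.
\end{lemma}

\begin{proof}
Let $\eta=n^{-c}$ with $c$ small, and $g=\log\max(|2\sin\theta|,\eta)$. This function has Lipschitz norm $O(1/\eta)$ and total variation $O(\log n)$. By Lemmas~\ref{l.zeros}(b) and~\ref{l.thouless},
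$$
\sum\Phi(A_j)+\sum g(\theta_i)\ge(L(A)-o(1))n.
$$
In the same way, the number of zeros in $[-\eta,\eta]$ is at most $n\nu_A([-2\eta,2\eta])+o(n/\log n)$. This is $o(n/\log n)$, since $\log|\sin\theta|$ is $\nu_A$-integrable. For each of these zeros, $g(\theta_i)-\log|2\sin\theta_i|=O(\log n)$ by Lemma~\ref{l.zeros}(c). Now use Lemma~\ref{l.zeros}(a).
\end{proof}

\subsection{Proof of Theorem~\ref{t.obs}}\label{ss.obs}

For a path of cocycles, let $W$ be the limit of $1/n$ times the winding of its $n$th iterate at $x$. By unique ergodicity and additivity up to $\pi$, the limit exists and does not depend on $x$. It is additive under concatenation and invariant under homotopy with fixed ends. For the path $AR_\theta$, $\theta\in[\theta_1,\theta_2]$, it equals $\pi\nu_A([\theta_1,\theta_2])$.

Let $\tau_s$ be the flow of $Y_v$. For the path $A\circ\tau_s$, $0\le s\le s_0$, the number $W$ is additive in $s_0$ and equals $s_0\deg_vA+O(1)$. So it equals $s_0\deg_vA$. Write $Q_x(u)=\det(u,S(x)u)$ with $\operatorname{tr}S=0$. The path
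$$
A_s(x)=e^{sS(fx)}A(\tau_sx)e^{-sS(x)}
$$
has the same $W$, and $\det(Au,\partial_sA_su)|_{s=0}$ is the left side of \eqref{e.mono}.

Suppose that this left side is at least $2c\|u\|^2$. For small $s>0$, the angle from $AR_{cs}u$ to $A_su$ is then positive for all $x$ and $u$. Hence
$$
\pi\nu_A([0,cs])\le s\deg_vA.
$$
After decreasing $c$, the same argument applies to $A'R_\theta$ for all $A'$ that are $C^1$-close to $A$ and all $|\theta|\le\theta_0$. So on $[-\theta_0,\theta_0]$ all the measures $\nu_{A'}$ have density at most $\deg_vA/(\pi c)$. Continuity of $L$ now follows from \eqref{e.thou}.

If $\deg_vA=0$, then $\nu_A$ vanishes near $0$. Suppose that $A$ is not uniformly hyperbolic. Then some orbit carries a bounded nonzero solution \cite{Y}. Truncating it gives, for any $\delta>0$, a finitely supported $u$ with $\|\cD u\|<\delta\|u\|$ in $\ell^2$. This inequality persists on an open set of base points. So a long segment carries at least $c_\delta n$ such sequences with separated supports. Interpolating linearly in each cell, we obtain functions in the domain of $D$ with $\|Du\|\le C\delta\|u\|$. Thus $\nu_A([-C\delta,C\delta])>0$, a contradiction. \qed

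\section{Proof of Theorem~\ref{t.main}}

The implications (b)$\Rightarrow$(c)$\Rightarrow$(d) are clear, and (d)$\Rightarrow$(a) has just been proved. For (a)$\Rightarrow$(b), fix $k\ge2$.

Call a smooth cocycle \emph{$(r,K)$-flat} if, after a constant rotation of coordinates, there are a ball $B$ of radius $r$ and times $n_-<0<n_+$ with $|n_\pm|\le\log^2r$ such that on $B$:
\begin{itemize}
\item both links have $\Gamma\le1/r$ and $|b|\ge r^{-K}$;
\item the matching function and its derivatives up to order $k$ are at most $r^K$.
\end{itemize}
The remaining assertions of the theorem follow at once from two propositions.

\begin{prop}\label{p.flat}
Let $A$ be smooth and not weakly monotonic, with $L(A)>0$. For every $K$, there are $(r,K)$-flat cocycles arbitrarily $C^k$-close to $A$, with $r$ arbitrarily small.
\end{prop}

\begin{prop}\label{p.rot}
For every $C_0$ there are $K$, $r_0$ and $C$ with the following property. If $A$ is $(r,K)$-flat with $r<r_0$ and $\|A\|_k\le C_0$, then $A$ is within $C^k$-distance $Cr$ of a cocycle that is smoothly conjugate to rotations. These can be taken constant if $A$ is homotopic to a constant.
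\end{prop}

In \S\ref{ss.bal} we turn the failure of \eqref{e.mono} into approximate solutions on which the forms $F_v$ cancel. In \S\ref{ss.exact} these become zeros of matching functions. In \S\ref{ss.flat} we couple many such zeros along one orbit, which proves Proposition~\ref{p.flat}. Until then, $A$ is as in that proposition. Proposition~\ref{p.rot} is proved in \S\S\ref{ss.gp}--\ref{ss.end}.

\subsection{Balanced Families}\label{ss.bal}

For a sequence $u$ along the orbit of $x$, write $F_v(u)=\sum_jF_v(f^jx,u(j))$. An \emph{$(m,\delta)$-balanced family} consists of points $z_i$ and sequences $u_i$ along their orbits, supported in $[-m,m]$, such that
$$
\sum\|u_i\|^2=1,\qquad\|\cD u_i\|\le\delta,\qquad\Big|\sum F_v(u_i)\Big|\le\delta|v|\quad(v\in Z).
$$

\begin{lemma}\label{l.bal}
There is $\beta\ge10$ with the following property. For every $M$ and arbitrarily large $m$, there is an $(m,m^{-M})$-balanced family with at most $d+1$ members such that the points $f^jz_i$, $|j|\le m^2$, are pairwise $m^{-\beta}$-apart.
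\end{lemma}

\begin{proof}
\step{Step 1: Long approximate solutions.}
We claim that for all $v\in Z$ and $\delta>0$, some orbit carries a finitely supported $u\ne0$ with
\begin{equation}\label{e.kyp}
F_v(u)+\delta^{-1}\|\cD u\|^2\le\delta\|u\|^2.
\end{equation}
We argue as in the Kalman--Yakubovich--Popov lemma of control theory. If the claim fails, the bounded quadratic form
$$
\sum_{j\ge0}\Big(F_v(f^jx,u(j))-\tfrac\delta2\|u(j)\|^2+\delta^{-1}\|\cD u(j)\|^2\Big)
$$
is at least $\frac\delta2\|u\|^2$ when $u(0)=0$. Its minimum for prescribed $u(0)$ is then a quadratic form $Q_x(u(0))$. This form is continuous in $x$, because the operators involved are uniformly coercive and strongly continuous in $x$. Restricting the minimum to $u(1)=A(x)u(0)$ gives
$$
Q_x(u)\le F_v(x,u)-\tfrac\delta2\|u\|^2+Q_{fx}(A(x)u).
$$
So $A$ would be weakly monotonic.

\step{Step 2: Cutting.}
Fix $M$ and let $m$ be large. Every nonzero solution on an orbit segment of length $m$ satisfies $\min\|u(j)\|\le m^{-M}\max\|u(j)\|$. To see this, write a second solution as $y=\alpha u+u^\perp/\|u\|^2$. Then
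\begin{equation}\label{e.second}
|\alpha(j+1)-\alpha(j)|\le C\|u(j)\|^{-2}.
\end{equation}
If the assertion failed, all products over subsegments would therefore be at most $m^C$. This bound persists, up to a factor $2$, for $AR_\theta$ with $|\theta|\le m^{-C-2}$. Some such $\theta$ is $m^{-C-4}$-far from all zeros. This contradicts Lemma~\ref{l.growth}.

Now take a unit $v\in Z$, and $u$ as in \eqref{e.kyp} with $\delta$ extremely small in terms of $m$. Divide $\Z$ into blocks of length $m$, and cut $u$ in each block at a point where $\|u(j)\|$ is least. On each block, $u$ differs from a solution by at most $e^{Cm}$ times the norm of $\cD u$ there. So the pieces $u'$ satisfy $\sum\|\cD u'\|^2\le Cm^{-2M}\|u\|^2$. Both $F_v$ and $\|\cdot\|^2$ are additive over the pieces. Hence some piece, once normalized, has
$$
F_v(u')+m^M\|\cD u'\|^2\le Cm^{-M}.
$$

Consider all unit sequences supported in $[-m,m]$ with $\|\cD u'\|^2\le Cm^{-M}$. We have shown that the convex hull of their linear forms $v\mapsto F_v(u')$ on $Z$ comes within $Cm^{-M}$ of the origin. Since $M$ is arbitrary, Carath\'eodory's theorem gives $(m,m^{-M})$-balanced families with at most $d+1$ members.

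\step{Step 3: Separation.}
Let $p$ be the least number of members that suffices for every $M$ and arbitrarily large $m$. It is enough to find $\beta$ such that, for large $m$, all $(m,m^{-\beta})$-balanced families with $p$ members are separated as required.

Take a family that is not. If $\beta$ is large, (U2) shows that the two close points come from different members. Transfer one of the two sequences to the orbit of the other. We get $u,u'$ on one orbit, supported in $[-3m^2,3m^2]$, with all errors at most $m^{C-\beta}$.

The Wronskian $\det(u(j),u'(j))$ is almost constant and vanishes outside the supports, so it is $O(m^{C-\beta})$. Therefore $uu^T+u'u'^T=\tilde u\tilde u^T+O(m^{C-\beta})$ at each time, for some vector $\tilde u$. These matrices are almost invariant. With suitable signs, this gives $\|\cD\tilde u\|\le m^{C-\beta/2}$. Replace $u,u'$ by $\tilde u$ and normalize. The result is a $(3m^2,m^{C-\beta/2})$-balanced family with $p-1$ members. By minimality of $p$, this cannot happen for every $\beta$ and arbitrarily large $m$.
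\end{proof}

\subsection{Exact Resonances}\label{ss.exact}

Put $\rho=m^{-\beta}/3$ and $w=\rho^{k+1}$.

\begin{lemma}\label{l.exact}
Let $u$ be supported in $[-m,m]$, with $w^{1/2}\le\|u\|\le1$ and $\|\cD u\|\le w^{32}$. The matrices on $[-m^2,m^2]$ can be changed by $O(w)$ so that there is a solution $\psi$ with $q(\pm m^2)=0$ and $\|\psi-u\|\le w$, and so that $[m,m^2]$ and $[-m^2,-m]$ have $\Gamma\le m^C$.
\end{lemma}

\begin{proof}
Let $h=w^4$ and $\varepsilon=w^8$. Wherever $\|u(j)\|\ge\varepsilon^2$, change $A_j$ by $O(\varepsilon^2)$ to make $\cD u(j)=0$. A \emph{valley} is a maximal interval on which $\|u(j)\|<h$ and which contains a time with $\|u(j)\|<\varepsilon^2$. It remains to repair $u$ in the valleys.

Take a bounded valley $(j_1,j_2)$. Let $i_1<i_2$ be its first and last times with $\|u(j)\|\le\varepsilon$. On $[j_1,i_1]$, $u$ is a solution with $c\varepsilon\le\|u(j)\|\le Ch$. Let $y$ be the solution there with $y(j_1)\perp u(j_1)$ and $\det(u,y)=1$. Then $\|y(i_1)\|\ge1/\varepsilon$, and $\|y(j)\|\le Cmh/\varepsilon^2$ by \eqref{e.second}. A change of $A_{j_1}$ of size $O(|s|/h^2)$ makes $u(j_1)$ continue as $u+sy$. Define $y'$ on $[i_2,j_2]$ symmetrically.

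On $[i_1,i_2]$, impose the conditions
$$
\psi(i_1)\in u(i_1)+\R y(i_1),\qquad\psi(i_2)\in u(i_2)+\R y'(i_2).
$$
In rotated coordinates, this is a Dirichlet problem with data at most $\varepsilon$. Multiply its matrices by a common $R_\theta$, $0\le\theta\le w$, so that all zeros are $cw/m^2$-far from $0$. Then $\Gamma'\le w^{-2}$, and the solution has $\|\psi(j)\|\le C\varepsilon w^{-2}$. So $\psi(i_1)=u(i_1)+sy(i_1)$ with $|s|\le C\varepsilon^2w^{-2}$. The required change of $A_{j_1}$ is $O(w^6)$, and $\|sy(j)\|\le Cmw^2$. The other side is the same.

In the right unbounded valley, use the condition $q(m^2)=0$ at the far end. Here $i_1\le m$, and we choose $\theta$ to avoid the zeros for $[m,m^2]$ as well. The left one is symmetric.
\end{proof}

\begin{lemma}\label{l.traps}
Let $p=2d(d+1)$. For arbitrarily large $m$ there is a smooth cocycle $A'$ with $\|A'-A\|_k\le1/m$ and $\|A'\|_l\le m^{C_l}$, equal to $A$ outside $Cm^2$ balls of radius $m^{-10}$, with the following property. There are points $\hat y_1,\dots,\hat y_p$ and matching functions $\hat\lambda_i$, each with its own coordinates and its own times $|n_\pm|\le2m^2$, such that:
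\begin{enumerate}
\item[(a)] $\hat\lambda_i(\hat y_i)=0$, and both links at $\hat y_i$ have $\Gamma\le e^{Cm}$ and $|b|\ge e^{cm^2}$;
\item[(b)] the covectors $\zeta_i=d\hat\lambda_i(\hat y_i)$ have norm at least $e^{-Cm}$, and $\max_i\zeta_i(v)\ge e^{-Cm}|v|$ for all $v\in Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a family from Lemma~\ref{l.bal} with $m^{-M}\le w^{32}$. Discard the members with $\|u_i\|<w^{1/2}$, and apply Lemma~\ref{l.exact} to the others. Realize each change by multiplying $A$ by a matrix function that is constant near the point in question and equals $\Id$ outside its $\rho$-ball. These balls are disjoint, and the $C^k$ cost is $O(w\rho^{-k})$.

Let $\psi$ be one of the solutions. Mark the time $j_*\in[-m,m]$ at which $\|\psi(j)\|$ is largest, and use coordinates there in which $\psi(j_*)$ is horizontal. Mark also $\pm m^2$.

We check the bounds in (a) for the link $[j_*,m^2]$. Its solution $u^+$ is a multiple of $\psi$. We have $\|\psi(m)\|\ge e^{-Cm}$, and the bound on $\Gamma$ for $[m,m^2]$ gives $|q(m)|\ge e^{-Cm}$. On $[j_*,m]$, the solution $u^-$ is at most $e^{Cm}$. On $[m,m^2]$, it is a combination of $\psi$ and the solution equal to $e_2$ at time $m$, with coefficients at most $e^{Cm}$. Hence $\Gamma'\le e^{Cm}$. Lemma~\ref{l.growth} on $[m,m^2]$ gives $\|\psi(m^2)\|\le e^{-cm^2}$, so $|b|=\|\psi(j_*)\|/\|\psi(m^2)\|\ge e^{cm^2}$. The left link is the same.

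Move each $z_i$ along its orbit so that $j_*=0$, and let $\lambda_i$ be its matching function. By \eqref{e.der}, these bounds persist within distance $e^{-Cm}$ of $z_i$. There the derivatives of $\lambda_i$ of any fixed order are at most $e^{Cm}$.

Put $c_i=\|\psi_i(0)\|^2$ and $\eta_i=d\lambda_i(z_i)$. We may assume $c_1\ge c/m$. By \eqref{e.vel}, $\sum c_i\eta_i|_Z=O(w)$. A kick in the $\rho$-ball about $z_1$ adds any function we like to $\lambda_1$. Change $\eta_1$ by $O(mw)$ in this way, keeping $\lambda_1(z_1)=0$, so that
\begin{equation}\label{e.balance}
\sum c_i\eta_i|_Z=0.
\end{equation}
We now arrange that \emph{for each unit $v\in Z$, some $\lambda_i$ has a zero near $z_i$ at which $Y_v\lambda_i\ge e^{-Cm}$}.

Suppose first that $|\eta_1|\ge w$. Consider the map $(y,s)\mapsto(\lambda_1(y),s\,d\lambda_1(y))$, with differentials written in the frame. Adding $\tau\,\Id$ to the Hessian at $z_1$ makes its Jacobian at $(z_1,1)$ a polynomial in $\tau$ of degree $d-1$, with leading coefficient $\pm|\eta_1|^2$. For some $\tau\in[0,w]$, the Jacobian is thus at least $cw^{d+1}$ in modulus. Let $\sigma=e^{-C_1m}$ with $C_1$ large. The inverse function theorem gives a zero $y$ and $s\in[\frac12,2]$ with $s\,d\lambda_1(y)=\eta_1+\sigma\langle v,\cdot\rangle$. By \eqref{e.balance},
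$$
c_1sY_v\lambda_1(y)+\sum_{i>1}c_i\eta_i(v)=c_1\sigma,
$$
so one of these zeros will do.

If $|\eta_1|<w$, change $\eta_1$ to $0$. As above, arrange that the Hessian $H$ has $|\det H|\ge cw^d$. Say $H$ has a positive eigenvalue; otherwise reverse the signs below. Subtract $\sigma^2$ from $\lambda_1$. In a chart centered at $z_1$, the function $\sigma^{-2}\lambda_1(\sigma y)$ is $O(\sigma e^{Cm})$-close in $C^1$ to $\frac12\langle Hy,y\rangle-1$ on $|y|\le e^{Cm}$. The zero set of the latter contains $\pm y_1,\dots,\pm y_d$ for a basis whose matrix and its inverse have norm at most $e^{Cm}$. For large $C_1$, $\lambda_1$ therefore has zeros with differentials $\sigma(\pm Hy_i+O(\sigma e^{Cm}))$. One of these will do.

In both cases, restrict to $Z$ the differentials at the zeros just found. Their closed convex hull contains a ball of radius $e^{-Cm}$ about $0$. By Carath\'eodory's theorem, applied to the vertices of a cross-polytope in that ball, $p$ of the zeros suffice for (b).
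\end{proof}

\subsection{Proof of Proposition~\ref{p.flat}}\label{ss.flat}

Take $A'$ from Lemma~\ref{l.traps}. Put $H=k+K$ and $n=\lceil\exp(m^{3/2})\rceil$. Thus $e^{Cm}=n^{o(1)}$, while $e^{-cm^2}$ is smaller than any power of $1/n$. Let $P$ be a large integer depending on $d$ and $H$. In this proof, constants may depend on $P$ and $H$.

\step{Step 1: A chain of resonances.}
For $0\le j<P^H$, let $i(j)\equiv j \pmod p$. Since $d\ge2$, the zero set of $\hat\lambda_i$ contains an arc through $\hat y_i$ of diameter $e^{-C_1m}$. Take $C_1$ so large that the variation of $d\hat\lambda_i$ along the arc is negligible compared with the lower bound in Lemma~\ref{l.traps}(b).

Choose successively points $y_j$ on the arc of index $i(j)$, so that $y_j$ is $e^{-Cm}$-far from $f^ly_{j'}$ whenever $|l|\le2m^2$ and $(l,j')\ne(0,j)$. At each stage only $O(m^2)$ small balls have to be avoided, so this is possible.

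Let $h(j)-1$ be the largest $e$ such that $P^e$ divides $j$. Put $x=y_0$. By (U2) there are times $0=n_0<n_1<\cdots$ with
$$
n_j-n_{j-1}=n^{h(j)}+O(\sqrt n),\qquad\dist(f^{n_j}x,y_j)\le n^{-c}.
$$
Mark these times, using at $n_j$ the coordinates of $\hat\lambda_{i(j)}$. Add a link of length $n^{H+1}$ at each end. A link of length about $n^h$ is said to have \emph{level} $h$.

Apply kicks that are constant near the $y_j$ and supported in balls of radius $e^{-Cm}$, so as to make $\hat\lambda_{i(j)}(f^{n_j}x)=0$. By the choice of the $y_j$, they do not interfere with one another. Their $C^l$ norms are at most $n^{-c}e^{C_lm}$.

Next multiply the cocycle by a constant $R_\theta$, $0\le\theta\le n^{-C_2}$, chosen so that all links have $\Gamma\le n^C$. By (U2), a link spends a fraction at most $m^{-10}$ of its time in the balls where $A'\ne A$. So Lemma~\ref{l.growth} applies, and
\begin{equation}\label{e.level}
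cn^h\le-\log|t(x)|\le Cn^h\quad\text{for a link of level $h$.}
\end{equation}

Regard the coefficients of \eqref{e.jac} as $H$-jets at $x$, in a chart and with a submultiplicative norm. Let $\fm$ be the ideal of jets vanishing at $x$. By \eqref{e.der} and \eqref{e.trunc}, the jet $\Lambda_j$ differs from that of the current $\hat\lambda_{i(j)}\circ f^{n_j}$ by at most $n^Ce^{-cm^2}$. In particular, $|\Lambda_j(x)|\le n^{1-C_2}$.

The points of our orbit segment are $n^{-C}$-apart. So a kick near $f^{n_j}x$ can add any jet of norm $\varepsilon$ to $\Lambda_j$ alone. Its $C^k$ cost is at most $\varepsilon n^{C_3}$, where $C_3$ does not depend on $C_2$. Take $C_2=C_3+2$, and use such kicks to make all $\Lambda_j(x)=0$.

\step{Step 2: A positive relation.}
Take $P$ consecutive marked times joined by links of level $1$, and renumber them $0,\dots,P-1$. We claim that
\begin{equation}\label{e.pos}
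\sum c_j\,d\Lambda_j(x)=0\quad\text{for some }c_j\in[n^{-C},2].
\end{equation}
Transport these covectors to $f^{n_0}x$. It suffices to show that for every $v\in\R^d$, one of them is at least $|v|/n$ on $v$. Indeed, their convex hull then contains $-n^{-C}$ times their sum.

Let $v(s)=\exp(sn\log U)v$. This is a polynomial of degree less than $d$. Normalize it so that $\max_{[0,P]}|v(s)|=1$, which gives $|v|\le1$. Since $(\log U)v(s)=v'(s)/n$, it lies within $O(1/n)$ of its orthogonal projection $v_Z(s)$ to $Z$. Put $s_j=(n_j-n_0)/n=j+O(n^{-1/2})$. Up to errors negligible compared with the bound in Lemma~\ref{l.traps}(b), the $j$th covector takes on $v$ the value $\zeta_{i(j)}(v_Z(s_j))$.

Consider the polynomials $\zeta_i(v_Z(s))$ and the coordinates of $v_Z(s)$. The nonzero ones have at most $(p+d)d$ complex roots in all. If $P$ is large, some interval spanned by $p$ consecutive indices is at distance at least $1$ from these roots. On its $\frac12$-neighborhood, each polynomial has constant sign and modulus at least $c$ times its maximum on $[0,P]$. In particular $|v_Z|\ge c$ there. Apply Lemma~\ref{l.traps}(b) at one point of the interval. The resulting $\zeta_i(v_Z(s))$ is at least $ce^{-Cm}$ on the whole neighborhood. That neighborhood contains an $s_j$ with $i(j)=i$, which proves \eqref{e.pos}.

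\step{Step 3: Raising the order of vanishing.}
We eliminate unknowns from \eqref{e.jac} in rounds $h=1,\dots,H$. Before round $h$, the remaining indices are the multiples of $P^{h-1}$, and the reduced system again has the form \eqref{e.jac}. Its links satisfy \eqref{e.level}, and
$$
\Lambda_j\in\fm^h,\qquad\|\Lambda_j\|,\ \|(t_j/t_j(x))^{\pm1}\|\le M_h,
$$
where $M_1=n^C$ and $M_h=\exp(Cn^{h-1})$ for $h\ge2$. In round $h$, call a jet \emph{negligible} if its norm is at most $\exp(-cn^h)$. Only negligible kicks will be used.

The links of level $h$ join the remaining indices into groups of $P$. Number one group $0,\dots,P-1$, and define
$$
\lambda_{P-1}=\Lambda_{P-1},\qquad\lambda_j=\Lambda_j-t_j^2/\lambda_{j+1}.
$$
We kick at $P-1,\dots,1$ in this order, so as to make $\lambda_0$ negligible modulo $\fm^{h+1}$.

For $h=1$, arrange that $\lambda_{j+1}(x)=t_j(x)\sqrt{c_j/c_{j+1}}$. Then $\lambda_j(x)$ is negligible, and $d\lambda_j=d\Lambda_j+(c_{j+1}/c_j)\,d\lambda_{j+1}$ at $x$, up to a negligible error. Now use \eqref{e.pos}.

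For $h\ge2$, recall that $h$th powers of linear forms span the homogeneous polynomials of degree $h$. For large $P$ there are thus fixed linear forms $\ell_j$ and numbers $|\alpha_j|\le CM_h$ with
$$
\sum_{j=0}^{P-1}\Lambda_j+\sum_{j=0}^{P-2}\alpha_j\ell_j^h\in\fm^{h+1}.
$$
By downward induction, the current $\lambda_{j+1}$ is the sum of some $\Delta\in\fm^h$ and a negligible jet. Kick it to
$$
\lambda_{j+1}=t_j\big(s+|t_j(x)|^{-1/h}\ell\big)+\Delta,\qquad s=\pm1,\quad\ell=\pm|\alpha_j|^{1/h}\ell_j.
$$
This kick is negligible because $h\ge2$. Modulo $\fm^{h+1}$,
$$
-\frac{t_j^2}{\lambda_{j+1}}\equiv\Delta-t_j\sum_{i=0}^hs^{i+1}|t_j(x)|^{-i/h}(-\ell)^i.
$$
The terms with $i<h$ are negligible. With the right signs, the term with $i=h$ contributes $\alpha_j\ell_j^h$. Summing over $j$, we find that $\lambda_0$ is negligible modulo $\fm^{h+1}$.

Now eliminate the indices $1,\dots,P-1$ of every group. Each eliminated block has determinant $\lambda_1\cdots\lambda_{P-1}$, of modulus at least $\exp(-Cn^h)$ at $x$. So its inverse has jet norm at most $\exp(Cn^h)$. The new diagonal coefficient is $\lambda_0$ plus a contribution from the preceding block. That contribution is negligible, because it contains the factor $t^2$ of a link of higher level. One more negligible kick puts the coefficient in $\fm^{h+1}$. The coefficient $t$ of the link leaving the group is multiplied by $\prod t_j/\lambda_{j+1}$. So the hypotheses for the next round hold.

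\step{Step 4: Conclusion.}
After round $H$, only time $0$ remains. Its coefficient is the matching function $\lambda$ of the whole segment, and its $H$-jet at $x$ vanishes. The eliminated system has determinant at least $\exp(-Cn^H)$ in modulus. By \eqref{e.schur}, the two parts of the segment on either side of time $0$ have $\Gamma\le\exp(Cn^H)$. Because of the end links, they have $|b|\ge\exp(cn^{H+1})$.

The final cocycle has $C^{H+1}$ norm at most $n^C$. Let $r=\exp(-n^{H+1/2})$. By \eqref{e.der} and Taylor's formula, the derivatives of $\lambda$ up to order $k$ on the $r$-ball about $x$ are at most $\exp(Cn^H)r^{H+1-k}\le r^K$. The other conditions for flatness follow from \eqref{e.der} and $|n_\pm|\le Cn^{H+1}$. All our perturbations tend to $0$ in $C^k$ as $m\to\infty$. \qed

\subsection{General Position}\label{ss.gp}

\begin{lemma}\label{l.gp}
Let $\|A\|_1\le C_0$, let $N$ be large, and let $0<w\le N^{-C}$. There is a smooth $W:X\to\R$ with $\|W\|_k\le w^{1/2}$ such that, for $AR_W$, no orbit segment of length $N$ contains $d+1$ disjoint subsegments with $\Gamma\ge w^{-d-2}$.
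\end{lemma}

\begin{proof}
Take a smooth partition of unity $(\chi_i)$ with bounded overlap and $\|\chi_i\|_k\le N^C$, so fine that no orbit segment of length $N$ visits a support twice. Let $W=w\sum\omega_i\chi_i$, with the $\omega_i$ independent and uniform in $[0,1]$. Put $\gamma=w^{d+2}$.

A given subsegment depends on at most $CN$ of the $\omega_i$. We estimate its resonances by the argument of \cite{S}. Adding $s$ to all of these variables shifts its zeros by $-ws$. By Lemma~\ref{l.zeros}(c), on each line in this direction the event $\Gamma\ge1/(2\gamma)$ occupies a set of $s$ of measure at most $N^C\gamma/w$. Each line enters the cube through one of at most $CN$ faces. So the event has probability at most $N^C\gamma/w$.

Disjoint subsegments give independent events. By the resolvent identity, it suffices to exclude $d+1$ such events for base points in a net of cardinality $N^C\gamma^{-d}$. The probability of failure is at most $N^C\gamma^{-d}(\gamma/w)^{d+1}=N^Cw$. This is less than $1$ if the exponent in the hypothesis is large enough.
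\end{proof}

\subsection{Proof of Proposition~\ref{p.rot}}\label{ss.end}

Constants now depend on $f$, $k$ and $C_0$, but \emph{not on $K$}. The same applies to the exponent whenever we say that a quantity is a power of $r$.

Let $B$ be the flat ball. Successive visits to $B$ are at least $r^{-c}>2\log^2r$ steps apart. Choose in turn, as powers of $r$:
\begin{itemize}
\item a length $\ell$ such that every orbit segment of length $\ell$ meets $\frac12B$;
\item the radius of a ball $B_1\subset\frac12B$ whose iterates $f^jB_1$, $0\le j\le\ell^6$, are disjoint;
\item a length $N$ such that every orbit segment of length $N/\ell^2$ contains a point of $\frac12B_1$ together with its next $\ell^6$ iterates.
\end{itemize}

\step{Step 1: Marked points and bad points.}
Take $\varphi_0:X\to[-r,r]$ equal to $-r$ on $\frac12B$ and to $r$ outside $\frac34B$, with $\|\varphi_0\|_l\le Cr^{1-l}$. Apply Lemma~\ref{l.gp} to $R_{\varphi_0}$ and look at one-step subsegments. We obtain $\varphi$ with $\|\varphi-\varphi_0\|_k<r/2$, and a power $\sigma<r/4$ of $r$, such that each orbit segment of length $3N$ has at most $d$ points with $|\varphi|\le2\sigma$. Call a point \emph{marked} if $\varphi<0$ there. Let $\chi$ be a cutoff equal to $1$ on $\{\varphi\le0\}$ and to $0$ on $\{\varphi\ge\sigma\}$.

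Apply Lemma~\ref{l.gp} to $A$, with length $3N$ and with $w$ a sufficiently high power of $r$. Put $A_1=AR_W$ and $\Gamma_0=w^{-d-2}$. By \eqref{e.der}, the two links in the definition of flatness still have $\Gamma\le2/r$ and $|b|\ge r^{-K}/2$. Their new matching function satisfies
$$
\|\chi\lambda\|_k\le\sigma^{-k}r^{-C}(r^K+w^{1/2})\le r
$$
if $K$ is large. The matching function of $A_2=A_1E^-(-\chi\lambda)$ vanishes at all marked points.

Let $\mathcal B$ be the closed set of points whose orbit over $[-\ell,\ell]$ contains either a point with $|\varphi|\le\sigma$ or a subsegment with $\Gamma\ge2\Gamma_0$ for $A_1$. Choose a power $\eta$ of $r$ such that on the $3\eta$-neighborhood of $\mathcal B$ the same holds with $2\sigma$ and $\Gamma_0$. Call the points of this neighborhood \emph{bad}. An orbit segment of length $N$ contains at most $C\ell$ bad points.

\step{Step 2: Making the links unipotent.}
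For a marked $x\notin\mathcal B$, the previous and next marked times are locally constant. On the two links that they determine, $A_2$ differs from $A_1$ only by the initial kicks. Let $\Lambda(x)$ and $t_\pm(x)$ be the coefficients of \eqref{e.jac} at $x$ for $A_2$. By \eqref{e.der} and \eqref{e.trunc}, they and their derivatives up to order $k$ are at most $r^{K-C}$.

Kick at these points by $|t_+|+|t_-|-\Lambda$, multiplied by a cutoff that is $0$ within distance $\eta$ of $\mathcal B$ and $1$ beyond distance $2\eta$. The boundary of the marked set lies in $\mathcal B$, so the resulting cocycle $A_3$ is smooth. Also $\|A_3-A_2\|_k\le r^{K-C}$.

Call a marked point \emph{good} if its distance to $\mathcal B$ exceeds $2\eta$. There $\Lambda=|t_+|+|t_-|$ for $A_3$. At a good point put $V=E^-(a^+-|t_+|)$, where $a^+$ refers to the next link of $A_3$. This matrix sends a solution to $(q,\ t_+q_+-|t_+|q)$, where $q_+$ is its value at the next marked time. By \eqref{e.jac}, a link $T$ between good points $x$ and $x'$ satisfies
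\begin{equation}\label{e.unip}
V(x')\,T\,V(x)^{-1}=\pm E^+(|b|),\qquad1\le|b|\le e^{C\ell}.
\end{equation}

\step{Step 3: An amplifier.}
Let $\Omega$ be the set of $x\in\frac12B_1$ such that no $f^jx$ with $0\le j\le\ell^6$ is bad. Every orbit segment of length $N$ meets $\Omega$. Let $\Omega_1\subset\Omega_2\subset B_1$ be its neighborhoods of radii $\eta'$ and $2\eta'$. Choose the power $\eta'$ of $r$ so that these iterates stay more than $2\eta$ away from $\mathcal B$ for $x\in\Omega_2$. Let $\vartheta$ be a cutoff equal to $1$ on $\Omega_1$ and supported in $\Omega_2$. Call a function \emph{tame} if its $C^k$ norm is at most $e^{C\ell^3}$.

Choose integers $h_0,\dots,h_I\ge0$ with $I\le7\ell^4$ and $|h_{i+1}-h_i|\le1$, having three peaks of height $\ell^4$. Require two consecutive zeros at each end and between successive peaks. For $x\in\Omega_2$, number the marked times starting from $x$ by $i=0,\dots,I$, and put $\rho_i=2^{\vartheta(x)h_i}$. For $0<i<I$, kick at the $i$th marked time by
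$$
|t_{i-1}|\Big(\frac{\rho_{i-1}}{\rho_i}-1\Big)+|t_i|\Big(\frac{\rho_{i+1}}{\rho_i}-1\Big)+\frac{g_i(x)}{\rho_i^2}.
$$
Here $g_i=0$ except at the peaks, where the $g_i$ are tame functions $\xi_1,\xi_2,\xi_3$ supported in $\Omega_1$. The resulting smooth cocycle $\tilde A$ satisfies
$$
\|\tilde A-A_3\|_k\le r^{K-C}+e^{C\ell^3}4^{-\ell^4}.
$$
Fix $K$ large enough for this and the earlier estimates. Then $\|\tilde A-A\|_k\le Cr$.

To compute the effect, substitute $q_i=\pm\rho_iv_i$ in \eqref{e.jac}, with signs that absorb those of the $t_i$. Put $c_i=|t_i|\rho_i\rho_{i+1}(v_{i+1}-v_i)$. The equations become
$$
v_{i+1}=v_i+\frac{|b_i|}{\rho_i\rho_{i+1}}c_i,\qquad c_i=c_{i-1}+g_iv_i.
$$
So in the coordinates $V$, the product over the $I$ links is
\begin{equation}\label{e.word}
\pm E^+(s_3)E^-(\xi_3)E^+(s_2)E^-(\xi_2)E^+(s_1)E^-(\xi_1)E^+(s_0).
\end{equation}
The $s_j$ are the sums of $|b_i|/(\rho_i\rho_{i+1})$ over the four parts into which the peaks divide the links. Their $C^k$ norms are at most $e^{C\ell}$, and $s_1,s_2\ge1$.

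Define $A_4=A_3V^{-1}E^+(\sum s_j-\sum|b_i|)V$ on $\Omega_2$, and $A_4=A_3$ elsewhere. By \eqref{e.unip}, products of $A_4$ over segments of length at most $N$ without bad points are at most $e^{C\ell}$. Since there are at most $C\ell$ bad points, $\|A_4^j\|_0\le e^{C\ell^2}$ for $0\le j\le N$. By the Leibniz rule, \emph{these iterates are tame}.

Let $G$ be a smooth tame $\SL(2,\R)$-valued map, equal to $\Id$ outside a compact subset of $\Omega_1$. On $\Omega_2$, put $\hat V=E^+(s_0)V$ and $T=E^+(s_1+s_2)\hat VG\hat V^{-1}$. We claim that $A_4G$ is smoothly conjugate to one of the cocycles $\tilde A$, provided that
\begin{equation}\label{e.adm}
T_{12}\ge e^{-C\ell^3}.
\end{equation}
Indeed, take
$$
\xi_2=\frac{T_{12}-s_1-s_2}{s_1s_2},\qquad
\xi_1=\frac{T_{11}-1-s_2\xi_2}{T_{12}},\qquad
\xi_3=\frac{T_{22}-1-s_1\xi_2}{T_{12}}.
$$
These are tame and vanish where $G=\Id$. The five middle factors of \eqref{e.word} multiply to $T$. So $\tilde A$ and $A_4G$ have the same iterate of order $\ell^6$ on $B_1$. They agree outside a compact subset of the tower over $B_1$. A conjugacy is given by $\tilde A^j(x)[(A_4G)^j(x)]^{-1}$ at $f^jx$, for $x\in B_1$ and $0\le j\le\ell^6$, and by $\Id$ elsewhere.

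\step{Step 4: An invariant conformal structure.}
Following the scheme of \cite{ABD}, we build a section that is invariant off a small set, and then correct the cocycle on that set. Let $\kappa:X\to[0,1]$ be a cutoff equal to $1$ on $\Omega$ and supported in $\Omega_1$. The weights
$$
\omega_j(x)=\kappa(f^jx)\prod_{0\le i<j}(1-\kappa(f^ix)),\qquad0\le j\le N,
$$
sum to $1$. The matrix $\sum\omega_j(A_4^j)^TA_4^j$ is tame and positive definite. Its determinant is at least $1$, by concavity of $\sqrt{\det}$. Let $S$ be its normalization to determinant $1$, and let $S'=A_4^T(S\circ f)A_4$. Then $S'=S$ wherever $\kappa=0$.

Put $e=\hat V^{-1}e_2$. By Cholesky factorization, there is a unique $G_0\in\SL(2,\R)$ with $G_0^TS'G_0=S$ and $G_0e=\alpha e$, $\alpha>0$. It is smooth and tame, and equals $\Id$ where $\kappa=0$. It satisfies \eqref{e.adm}, since $T_{12}=\alpha(s_1+s_2)$. The map $S^{1/2}$ conjugates $A_4G_0$ to a tame cocycle of rotations $R_\phi$. This proves the first assertion.

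\step{Step 5: A constant angle.}
If $A$ is homotopic to a constant, then so is $R_\phi$, and $\phi$ can be taken real-valued and tame. Let $\theta$ be a tame function supported in $\Omega_1$, with $|\theta|\le e^{-C_1\ell^3}$ and $C_1$ large. Then $G=G_0S^{-1/2}R_\theta S^{1/2}$ still satisfies \eqref{e.adm}, and $A_4G$ is conjugate to $R_{\phi+\theta}$.

Let $\bar\phi$ be the Birkhoff average of $\phi-\int\phi\,d\mu$ over $\lceil e^{C_2\ell^3}\rceil$ steps. It is tame, and smoothly cohomologous to $\phi-\int\phi\,d\mu$. By (U2), $|\bar\phi|\le e^{-C_1\ell^3}/(N+1)$ if $C_2$ is large. The function
$$
\theta=-\sum_{j=0}^N(\omega_j\bar\phi)\circ f^{-j}
$$
has the required properties, and it is smoothly cohomologous to $-\bar\phi$. So $R_{\phi+\theta}$ is smoothly conjugate to a constant rotation. This proves Proposition~\ref{p.rot}, and with it Theorem~\ref{t.main}. \qed

\appendix
\section{The Examples}\label{a.ex}

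\emph{Affine maps.} Let $f(x)=Ux+a$ on $\T^d$, with $U\in\SL(d,\Z)$ unipotent. Assume that $\dist(l\cdot a,\Z)\ge c|l|^{-C}$ for all nonzero $l\in\Z^d$ fixed by $U^T$. Constant vector fields give (U1). For any nonzero $l\in\Z^d$, let $s$ be maximal with $l'=(U^T-\Id)^sl\ne0$. Then $j\mapsto l\cdot f^jx$ is a polynomial of degree $s+1$, with leading coefficient $l'\cdot a/(s+1)!$. Weyl's inequality bounds the averages of $e^{2\pi il\cdot f^jx}$ by $C|l|^Cn^{-c}$. Fej\'er approximation gives the first part of (U2). A nonzero $l$ fixed by $U^T$ defines a Diophantine circle factor, which gives the second.

\emph{Nilmanifolds.} For $f(x)=ax$ on a nilmanifold, right-invariant fields give (U1) with $U=\operatorname{Ad}a$. The quantitative Leibman theorem of Green and Tao \cite{GT} states the following. If an orbit segment of length $n$ is not $\delta$-equidistributed, then some nontrivial horizontal character $\chi$ of size at most $\delta^{-C}$ has $\dist(\chi(a),\Z)\le\delta^{-C}/n$. The Diophantine condition excludes this for $\delta=n^{-c}$. A circle factor again gives the second part of (U2).

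\emph{Horocycle maps.} Property (U1) holds in the same way. Polynomial equidistribution for smooth functions is due to Venkatesh \cite{V}; see also \cite{FFT}. It extends to Lipschitz functions by smoothing. If $\dist(f^nx,x)\le n^{-3}$ with $n$ large, the lattice contains a nontrivial element of trace $2+O(n^{-2})$. This is impossible in a cocompact lattice. For bounded $n$, use the absence of periodic points.

\end{document}
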